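\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\W}{\mathcal W}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Boundary Weights in the Critical Random-Cluster Model]{Boundary Weights in the Critical Random-Cluster Model: Dynamic Heights and Exact Thresholds}
\author{Claude}
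\date{Autonomous unpublished manuscript}

\begin{abstract}
For cluster weight $Q>4$, the critical random-cluster model on the square lattice has a free and a wired phase. We give each cluster that touches the boundary a weight $Q_b\in[1,Q]$ and determine which phase is seen in a large box. The limit is wired if $Q_b$ is less than $\sqrt Q\,\big(\sqrt{2+\sqrt Q}-1\big)$, free if $Q_b$ is greater, and neither in case of equality. For diamonds the threshold is the self-dual value $\sqrt Q$, and for boxes without their perimeter it takes a third value. For these domains this closes the window left open by Glazman and Peled. It also shows that no threshold is valid for all domains.

The proof starts from the change of representation that relates dynamic ASEP to ASEP. The boundary weight plays the role of the dynamic parameter, and eigenfunctions of twisted primitive elements convert it into a boundary field for the six-vertex model. The threshold is the point where this field vanishes. A cluster representation of the six-vertex model and a half-plane limit then show that the sign of the field decides the phase in the bulk.
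\end{abstract}
\maketitle

\section{Introduction}
This paper is about the way a boundary selects a phase at a first-order transition. We work with the critical random-cluster model on $\Z^2$ with cluster weight $Q>4$, for which the free measure $\phi^0$ and the wired measure $\phi^1$ are different. In a finite domain we give each cluster that touches the boundary a weight $Q_b\in[1,Q]$ in place of $Q$. The values $Q_b=Q$ and $Q_b=1$ are the free and the wired boundary condition. For integer $Q$ and $Q_b$ this is the Potts model in which the boundary spins may use only $Q_b$ of the $Q$ colours. We find the exact value of $Q_b$ at which the phase in the middle of a large box changes.

Discontinuity of the transition for all $Q>4$ was proved by Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT}, and a short proof was given by Ray and Spinka \cite{RS1}. Glazman and Manolescu \cite{GM} showed that every Gibbs measure is a mixture of $\phi^0$ and $\phi^1$. These results do not say which phase a given boundary produces. For a different interpolation, with weakened boundary couplings, this was studied for large $Q$ by Borgs, Koteck\'y and Medved' \cite{BKM}.

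The closest earlier result is due to Glazman and Peled \cite{GP}. Write $\sqrt Q=2\cosh\la$. They proved that the infinite-volume limit is wired for $Q_b\le e^{-\la}\sqrt Q$ and free for $Q_b\ge e^{\la}\sqrt Q$, for general sequences of domains. They left open what happens in between. Planar duality exchanges $Q_b$ and $Q/Q_b$, so the natural guess is a transition at $Q_b=\sqrt Q$. To our knowledge the location of the transition was not known for any $Q>4$.

We determine it for every $Q>4$ and for three families of domains, see Table \ref{tab}. The guess $\sqrt Q$ is right for diamonds and wrong for boxes. In particular, there is an interval of boundary weights for which the limit depends on the shape of the domains.

\begin{table}[h]
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|l|l|c|c|}
\hline
Type & Domain & Threshold for $Q_b$ & $Q=9$ & $Q\to\infty$\\ \hline
3 & Box & $\sqrt Q\,\big(\sqrt{2+\sqrt Q}-1\big)$ & $3.708\ldots$ & $\sim Q^{3/4}$\\ \hline
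2 & Diamond & $\sqrt Q$ & $3$ & $Q^{1/2}$\\ \hline
1 & Box without its perimeter & $\sqrt Q\big/\big(\sqrt{2+\sqrt Q}-1\big)$ & $2.427\ldots$ & $\sim Q^{1/4}$\\ \hline
\end{tabular}\vspace{0.1cm}
\caption{The thresholds. For $Q=9$ the window left open in \cite{GP} is $1.145\ldots<Q_b<7.854\ldots$.}\label{tab}
\end{table}

The idea behind the proof comes from interacting particle systems. Groenevelt and Wagenaar \cite{GW} show that dynamic ASEP, whose rates depend on a height function with boundary value $\rho$, is ASEP written in another basis. This basis consists of products of eigenfunctions of twisted primitive elements of $\mathcal U_q(\mathfrak{sl}_2)$. We use the same change of representation in the opposite direction. The open window is exactly the range of
\[
Q_b=\sqrt Q\,\frac{\cosh\la(\rho+1)}{\cosh\la\rho},\qquad\rho\in\R,
\]
and such a boundary weight corresponds to boundary heights that alternate between $\rho$ and $\rho+1$. In the non-dynamic representation, which here is the six-vertex model, it becomes a boundary field that is affine in $\rho$. The six-vertex model is symmetric under reversal of all arrows. This symmetry is hidden in the random-cluster model, and it locates the threshold.

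Several ingredients have earlier sources. The passage between height and vertex models goes back to Baxter \cite{Bax}. Loop models with a separate weight for boundary loops, parametrized by a ratio like the one above, appear in \cite{MS,JS}, and their relation to boundary terms of the XXZ chain is studied in \cite{NRG}. In the bulk we use the coupling of Baxter, Kelland and Wu \cite{BKW}. Arrow reversal is also the key to \cite{GP}, where it is applied to flat boundary conditions, corresponding to $\rho=\pm\infty$. The cluster representation of the six-vertex model that we need is that of \cite{ELM,GP,RS2}. The use of half-plane states follows the theory of wetting \cite{FP}, and the appendix adapts the argument of Burton and Keane \cite{BK}.

\subsection{Outlook}
Our proof gives no rate of convergence. At the threshold we exclude both pure phases, but we do not compute the weights of the mixture. We also treat only domains whose sides are all of one of the three types. For a side with another slope, the field of Section \ref{sec:rep} in general does not vanish for any $\rho$, and we do not know the threshold. Finally, it would be interesting to find the smallest window outside which the limit is the same for all simply connected domains. Our results show that this window has nonempty interior.

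\subsection{Outline of the paper}
Section \ref{sec:model} recalls the model and its loop representation. The main results are stated in Section \ref{sec:results}, without reference to heights or quantum algebras. In Section \ref{sec:rep} we carry out the change of representation. Section \ref{sec:half} describes what is seen near the boundary if the bulk is wired, and Section \ref{sec:mag} contains two estimates on the boundary magnetization. These are combined in Section \ref{sec:proofs}. A counting lemma is proved in the appendix.

\subsection{Preliminaries and notations}
We fix $Q>4$ and define $\la>0$ and $\mathsf c>2$ by
\[
\sqrt Q=2\cosh\la,\qquad \mathsf c=2\cosh(\la/2)=\sqrt{2+\sqrt Q}.
\]
Distances are measured in the maximum norm, and $\Lambda_n$ is the set of edges of $\Z^2$ contained in $[-n,n]^2$. Convergence of measures is weak convergence, and $\preceq$ is stochastic domination. The letter $C$ stands for constants that do not depend on $n$.

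We use standard facts from \cite{Gr}. The free critical measure $\phi^0_U$ on a finite edge set $U$ increases to $\phi^0$ as $U$ grows, and $\phi^1$ is the dual of $\phi^0$. The only deep input is the following.

\begin{theorem}[\cite{DGHMT}]\label{thm:exp}
There are $C,\gamma>0$ such that, under $\phi^0$, the cluster of the origin reaches distance $n$ with probability at most $Ce^{-\gamma n}$.
\end{theorem}

By duality, $\phi^1$-almost surely there is an infinite cluster, and it contains a circuit around every box.

\section{The random-cluster model with a boundary weight}\label{sec:model}
\subsection{Tiles and rectangles}
The \emph{tile} of an edge $e$ of $\Z^2$ is the square whose diagonals are $e$ and the dual edge $e^*$. Its vertices are two \emph{primal sites} and two \emph{dual sites}. Each of its four \emph{sides} joins a primal site to a dual site. We identify an edge with its tile.

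\begin{definition}
A \emph{rectangle of type $k$} is the set $D$ of all edges whose midpoints lie in a closed Euclidean rectangle, with side lengths at least $3$, that is bounded by lines of the form
\[
x_i\in\Z\quad(k=3),\qquad x_1\pm x_2\in\Z+\tfrac12\quad(k=2),\qquad x_i\in\Z+\tfrac12\quad(k=1).
\]
\end{definition}

The three domains in Table \ref{tab} are examples. The tiles of $D$ form a closed disc, and primal and dual sites alternate along its boundary. A primal boundary site belongs to $k$ tiles of $D$ and a dual boundary site to $4-k$. The only exceptions are four \emph{corners} $f_1,\dots,f_4$, each of which belongs to one tile fewer. We write $\partial D$ for the set of primal boundary sites and $L=|\partial D|$. The $2L$ sides of tiles that lie on the boundary are called \emph{outer sides}.

\subsection{The measure}
Let $\om\subset D$ be a set of open edges. A cluster of $\om$ is a \emph{boundary cluster} if it meets $\partial D$, and an \emph{interior cluster} otherwise. Let $\kappa_\partial(\om)$ and $\kappa(\om)$ be their numbers. It is convenient to put $y=Q_b/\sqrt Q\in[Q^{-1/2},Q^{1/2}]$ and to define
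\[
\phi_D^y(\om)\propto Q^{|\om|/2}\,Q^{\kappa(\om)}\,Q_b^{\kappa_\partial(\om)}.
\]

\begin{lemma}\label{lem:basic}\*
\begin{enumerate}[label=(\roman*)]
\item The measure $\phi^y_D$, conditioned on the states of any set of edges, is stochastically increasing in these states and decreasing in $y$.
\item (Finite energy.) Given all other edges, an edge takes either state with probability at least $1/(1+\sqrt Q)$.
\item Given the boundary clusters, the set $U$ of edges that do not touch them has law $\phi^0_U\preceq\phi^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given all other edges, the odds that $e$ is open are $\sqrt Q$ if its endpoints are connected without $e$. They are $\sqrt Q/Q_b$ if the endpoints lie in different boundary clusters, and $\sqrt Q/Q$ otherwise. This gives (ii). The odds increase with $\om$ and decrease with $Q_b$, so Holley's criterion gives (i). For (iii), note that every cluster in $U$ has weight $Q$.
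\end{proof}

\subsection{Loops and duality}
In each tile draw two quarter circles that join midpoints of adjacent sides. They are centred at the dual sites if the edge is open, and at the primal sites if it is closed. The resulting curves, called \emph{strands}, separate primal from dual clusters. They consist of $\ell(\om)$ closed \emph{loops} and $L$ \emph{arcs} that join outer sides.

Let $\kappa^*$ and $\kappa^*_\partial$ count the interior and the boundary dual clusters. Each loop is the outer boundary of exactly one interior cluster, primal or dual, so $\ell=\kappa+\kappa^*$. By Euler's formula, $\kappa^*-|\om|-\kappa-\kappa_\partial$ does not depend on $\om$. Hence
\begin{equation}\label{eq:loop}
\phi^y_D(\om)\propto Q^{\ell(\om)/2}\,y^{\kappa_\partial(\om)}.
\end{equation}
The arcs cut the disc into $L+1$ regions, one for each primal or dual boundary cluster, so $\kappa_\partial+\kappa_\partial^*=L+1$. It follows that duality maps the model of type $k$ with parameter $y$ to the model of type $4-k$ with parameter $1/y$.

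\section{Boundary thresholds}\label{sec:results}
From now on $(D_n)$ is a sequence of rectangles of a fixed type $k$, with $\Lambda_n\subset D_n\subset\Lambda_{Cn}$. Define
\begin{equation}\label{eq:yk}
y_k=\frac{\cosh(k\la/4)}{\cosh((4-k)\la/4)},\qquad\text{so that}\qquad y_3=\mathsf c-1,\quad y_2=1,\quad y_1=\frac1{\mathsf c-1}.
\end{equation}
Our main result says that $y_k$ is the threshold.

\begin{theorem}\label{thm:main}
Let $Q>4$ and $y\in[Q^{-1/2},Q^{1/2}]$.
\begin{enumerate}[label=(\roman*)]
\item If $y>y_k$, then $\phi^y_{D_n}\to\phi^0$.
\item If $y<y_k$, then $\phi^y_{D_n}\to\phi^1$.
\item If $y=y_k$, then no subsequence of $\phi^y_{D_n}$ converges to $\phi^0$ or to $\phi^1$.
\end{enumerate}
\end{theorem}
The proof is completed in Section \ref{sec:proofs}. Here is the argument for (i) in brief.
\begin{proof}[Sketch of proof]
The model is a six-vertex model with a boundary field that has the sign of $y-y_k$. Suppose that the wired phase survives for some $y>y_k$. Then, near a typical boundary point, we see the wired half-plane measure with positive probability. The positive field forces this measure to have nonnegative boundary magnetization. At $y=y_k$, however, its boundary magnetization is strictly negative. Letting $y\downarrow y_k$ gives a contradiction.
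\end{proof}

Since $\mathsf c>2$, we have $y_1<1<y_3$. Taking $k=3$ and $k=1$ in the theorem gives the following.
\begin{corollary}\label{cor:shape}
Let $y_1<y<y_3$. Then the limit is wired along boxes and free along boxes without their perimeter. In particular, there is an increasing sequence of domains exhausting $\Z^2$ along which the measures do not converge.
\end{corollary}

\begin{corollary}\label{cor:potts}
Let $Q\ge5$ and $1\le Q_b\le Q$ be integers. Consider the critical $Q$-state Potts model on $D_n$, conditioned on all spins in $\partial D_n$ lying in $\{1,\dots,Q_b\}$. If $Q_b>y_k\sqrt Q$, it converges to the disordered state. If $Q_b<y_k\sqrt Q$, it converges to the uniform mixture of the ordered states with colours $1,\dots,Q_b$.
\end{corollary}

\begin{remark}\*
\begin{itemize}
\item For $Q=9$, three boundary colours order a box, but they do not order the same box once its perimeter edges are deleted.
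\item The large-$Q$ behaviour can be checked by hand. In a box with $m^2$ vertices, the fully open configuration has weight $Q^{m(m-1)}Q_b$ and the empty one has weight $Q^{(m-2)^2}Q_b^{4m-4}$. For large $m$ these balance at $Q_b=Q^{3/4}$.
\end{itemize}
\end{remark}

\section{The change of representation}\label{sec:rep}
\subsection{The dynamic parameter}
In this section $e^{-\la}<y<e^{\la}$. There is then a unique $\rho\in\R$ with
\begin{equation}\label{eq:rho}
y=\frac{\cosh\la(\rho+1)}{\cosh\la\rho},\qquad\text{and we put}\qquad b=\frac\la2\Big(\rho+1-\frac k4\Big).
\end{equation}
The map $\rho\mapsto y$ is increasing, so $b$ has the sign of $y-y_k$.

Let us explain where this parametrization comes from. Take $q=e^{\la}$ and one particle per site in \cite{GW}. Up to a site-dependent normalization, the one-site duality function is the vector $(1,q^{h})$ for a step from height $h$ to $h+1$, and $(1,-q^{-h})$ for a step from $h$ to $h-1$. For heights that alternate between $\rho$ and $\rho+1$, the nested product of these functions is a plain tensor product of the vectors
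\[
v_+=(1,q^{\rho}),\qquad v_-=(1,-q^{-\rho-1}).
\]
An arc contracts two of these vectors with the invariant form $\langle v,v'\rangle=q\,v_1v'_0-v_0v'_1$, which gives
\[
\langle v_+,v_-\rangle=2\cosh\la(\rho+1),\qquad\langle v_-,v_+\rangle=-2\cosh\la\rho.
\]
So the nonlocal weight $y^{\kappa_\partial}$ is produced by a product state on the boundary. We now give a version of this observation with positive weights, together with a direct proof.

\subsection{Spins and heights}
A \emph{spin configuration} $s$ assigns a value $s_\sigma=\pm1$ to each side $\sigma$ of each tile of $D$. We write $s\sim\om$ if $s$ is constant along every strand of $\om$. In that case there is a \emph{height function} $h$ on the sites, unique up to a constant, such that
\[
s_\sigma=h(\text{primal site of }\sigma)-h(\text{dual site of }\sigma).
\]
It is constant on primal and on dual clusters. Reversing the arrows of the six-vertex model is the map $s\mapsto-s$.

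Fix a primal boundary site $o$. The \emph{inside} of a loop is its bounded side, and the inside of an arc is the side that does not contain $o$. A strand is \emph{primal} or \emph{dual} according to the sites adjacent to it on the inside. Its \emph{jump} is the height just inside minus the height just outside. So the jump equals the spin for a primal strand, and minus the spin for a dual strand.

Give a quarter circle with spin $s$ the weight $e^{\la s/4}$ if it is centred at a primal site, and $e^{-\la s/4}$ if it is centred at a dual site. Let $T(\om,s)$ be the product of these weights, and define
\begin{equation}\label{eq:joint}
\PP^y_D(\om,s)\propto\one\{s\sim\om\}\,T(\om,s)\,\exp\Big(b\sum_{\sigma\text{ outer}}s_\sigma+\frac\la4\sum_{i=1}^4\big(h(f_i)-h(o)\big)\Big).
\end{equation}

\begin{proposition}\label{prop:rep}
Under $\PP^y_D$, the law of $\om$ is $\phi^y_D$. Given $\om$, the jumps of the strands are independent. Their means are $\tanh\la$ for a loop, $\tanh\la(\rho+1)$ for a primal arc and $-\tanh\la\rho$ for a dual arc.
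\end{proposition}
\begin{proof}
The weight \eqref{eq:joint} factorizes over the strands. Consider a strand with jump $j$, and let $w$ be its number of quarter turns towards the inside minus its number of quarter turns away from it. Its contribution to $T$ is $e^{\la jw/4}$. A loop has $w=4$ and does not contribute to the exponential in \eqref{eq:joint}, so its weight is $e^{\la j}$.

An arc meets the boundary at right angles. A boundary site that belongs to $d$ tiles has exterior angle $(2-d)\pi/2$. Since the boundary of the inside of the arc turns by $2\pi$ in total,
\[
w=2-\sum_f(2-d_f),
\]
where $f$ runs over the boundary sites inside the arc. Suppose that $t$ of these are corners. For a primal arc, the sites alternate and both the first and the last are primal, so $w=k-t$. For a dual arc we get $w=4-k-t$. The corner term in \eqref{eq:joint} contributes $e^{\la jt/4}$, which cancels the dependence on $t$. The two outer sides contribute $e^{2bj}$ for a primal arc and $e^{-2bj}$ for a dual arc. By \eqref{eq:rho}, the total weights are $e^{\la(\rho+1)j}$ and $e^{-\la\rho j}$. This proves the second statement.

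Summing over the jumps gives $\sqrt Q$ for a loop, $2\cosh\la(\rho+1)$ for a primal arc and $2\cosh\la\rho$ for a dual arc. Each of the $L+1$ regions, except the one containing $o$, lies directly inside exactly one arc. So there are $\kappa_\partial-1$ primal arcs among the $L$ arcs, and we obtain \eqref{eq:loop}.
\end{proof}

\subsection{Components}
We now sum over $\om$ instead. Number the sides of a tile cyclically, so that sides $1$ and $2$ meet at a primal site. The sum over the two states of its edge is
\begin{equation}\label{eq:six}
\begin{split}
&\one\{s_1=s_2,\,s_3=s_4\}\,e^{\la(s_1+s_3)/4}+\one\{s_2=s_3,\,s_4=s_1\}\,e^{-\la(s_1+s_3)/4}\\
&\quad=\one\{s_1=s_2,\,s_3=s_4\}+\one\{s_2=s_3,\,s_4=s_1\}+(\mathsf c-2)\,\one\{s_1=s_2=s_3=s_4\}.
\end{split}
\end{equation}
This is the six-vertex weight with parameters $(1,1,\mathsf c)$, and it is invariant under $s\mapsto-s$.

Introduce a variable $\eta$ that selects one of the three terms on the right-hand side at each tile. The selected term joins the sides of the tile in two pairs, or it joins all four. In the last case the tile is \emph{glued}. The resulting classes of sides are called \emph{components}. We extend $\PP^y_D$ to a law of $(\om,s,\eta)$, with $\om$ and $\eta$ independent given $s$.

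Walking along the boundary, we can write the exponent in \eqref{eq:joint} as a linear function $\sum_\sigma\beta_\sigma s_\sigma$ of the outer spins. For a component $K$, put $a_K=\sum_{\sigma\in K}\beta_\sigma$, and let $m_K$ be its number of outer sides. By \eqref{eq:six}, the law of $\eta$ is proportional to
\begin{equation}\label{eq:eta}
(\mathsf c-2)^{\#\text{glued tiles}}\prod_K2\cosh a_K.
\end{equation}
Given $\eta$, each component carries a single spin $s_K$. These spins are independent, with
\begin{equation}\label{eq:signs}
\PP^y_D(s_K=\pm1\mid\eta)=\frac{e^{\pm a_K}}{2\cosh a_K}.
\end{equation}

The components have a tree structure. Connect the two primal sites of a tile if $\eta$ joins sides $2$ and $3$, and connect its two dual sites if $\eta$ joins sides $1$ and $2$. Call the resulting connected sets of sites \emph{nodes}. The height is constant on each node. All sides of a component $K$ have their primal site in one node $P(K)$ and their dual site in one node $P^*(K)$, and $s_K=h(P(K))-h(P^*(K))$. Regard $K$ as an edge between these two nodes. The resulting graph is connected. It has no cycles, because every choice of the spins $s_K$ comes from a height function. We call $K$ \emph{exceptional} if it lies on the path in this tree from $o$ to one of the corners.

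\begin{lemma}\label{lem:comp}
Let $b\ge0$.
\begin{enumerate}[label=(\roman*)]
\item We have $|a_K-bm_K|\le\la$, and $a_K=bm_K$ if $K$ is not exceptional.
\item Given $\eta$ at all other tiles, a tile is glued with probability at least some $\eps_0=\eps_0(Q)>0$.
\item In $D_n$, the expected number of exceptional components is $o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference $h(f_i)-h(o)$ is a sum of terms $\pm s_K$, one for each edge of the tree path from $o$ to $f_i$. This gives (i).

Gluing a tile merges at most two components. If their fields are $a$ and $a'$, the product in \eqref{eq:eta} is multiplied by
\begin{equation}\label{eq:merge}
\tfrac12(1+\tanh a\tanh a').
\end{equation}
By (i) we have $a,a'\ge-\la$, so this factor is at least $\frac12(1-\tanh\la)$. This gives (ii).

There are two ways to walk along the boundary from $o$ to $f_i$. Each gives a walk in the tree, which must use every edge of the tree path. So a component on this path has an outer side on both parts of the boundary. For fixed $R$ and large $n$, it therefore has diameter at least $R$, or it has an outer side within distance $CR$ of $o$ or $f_i$. There are $O(R)$ components of the second kind. By (ii) and Lemma \ref{lem:BK}, the expected number of the first kind is at most $\delta_RL$, where $\delta_R\to0$ as $R\to\infty$. This gives (iii).
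\end{proof}

\section{Half-plane limits}\label{sec:half}
\subsection{The wired half-plane measure}
Let $\HH$ be the set of edges whose midpoints lie in a closed half-plane bounded by a line of type $k$. We call its boundary the \emph{wall}, and fix a primal site $x_0$ on the wall. Let $B_R$ be rectangles of type $k$ that stand on the wall, contain $x_0$, have side lengths of order $R$ and increase to $\HH$.

For a finite set $U\subset\HH$, let $\psi^y_U$ be the measure $\phi^y_D$ conditioned on all edges outside $U$ being open. Here $D$ is any sufficiently large rectangle standing on the wall. By Lemma \ref{lem:basic}(i), $\psi^y_U$ decreases to a limit $\psi^y$ as $U$ increases to $\HH$. This limit is decreasing in $y$ and invariant under translations along the wall.

An \emph{arch over $B_r$} is an open simple path in $\HH\setminus B_r$ that joins a wall site to the left of $B_r$ with a wall site to its right. Let $A_{r,R}$ be the event that there is such an arch in $B_R$. An arch is part of a boundary cluster. So under $\phi^y_D$, given the outermost such arch and all edges that are not below it, the set $U$ of edges below it has law $\psi^y_U$. Since $B_r\subset U\subset B_R$, for every increasing event $E$ that depends on $B_r$,
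\begin{equation}\label{eq:arch}
\psi^y(E)\le\psi^y_{B_R}(E)\le\psi^y_U(E)\le\psi^y_{B_r}(E).
\end{equation}
The event that the outermost arch in $B_R$ is a given path depends on finitely many edges. Hence this Markov property also holds for $\psi^y$, and for limits of the measures $\phi^y_D$ as $D$ increases to $\HH$.

Let $\W$ be the event that there is an infinite cluster and an arch over every $B_r$. It is increasing and invariant under translations along the wall. On $\W$ all strands are finite, and the infinite cluster contains every arch over $B_r$ once $r$ is large.

Suppose that $\psi^y(\W)=1$ and $e^{-\la}<y<e^\la$. We then define a law $\PP^y$ of $(\om,s)$ on $\HH$ by sampling $\om$ from $\psi^y$ and choosing the jumps as in Proposition \ref{prop:rep}. The inside of a strand is now its bounded side. The \emph{boundary magnetization} is
\[
m(y)=\tfrac12\,\EE^y[s_{\sigma_1}+s_{\sigma_2}],
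\]
where $\sigma_1$ and $\sigma_2$ are the two outer sides at $x_0$. The conditional law of finitely many spins given $\om$ depends only on the strands through them. It is therefore continuous in $(\om,y)$ at every $\om$ whose strands are all finite.

\begin{lemma}\label{lem:cont}
Suppose that $\psi^{y'}(\W)=1$ for some $y'>y_k$. Then $\psi^y(\W)=1$ for all $y\le y'$, and $m(y)\to m(y_k)$ as $y\downarrow y_k$.
\end{lemma}
\begin{proof}
The first claim follows from monotonicity. Let $E$ be an increasing event that depends on $B_r$. For $y_k<y\le y'$, the Markov property and \eqref{eq:arch} give
\[
\psi^{y_k}(E)\ge\psi^y(E)\ge\psi^{y'}(A_{r,R})\,\psi^y_{B_R}(E).
\]
Let $y\downarrow y_k$ and then $R\to\infty$. The right-hand side tends to $\psi^{y_k}(E)$. So $\psi^y\to\psi^{y_k}$, and the second claim follows from the continuity noted above.
\end{proof}

\subsection{The view from the boundary}
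Choose one of the four sides of the rectangle $D_n$, and a uniformly random site of $\partial D_n$ on this side. Apply a lattice symmetry that puts this side on the wall, $D_n$ in $\HH$, and the chosen site at $x_0$. A \emph{boundary limit} is a subsequential limit $\nu$ of the laws of $(\om,s)$ obtained in this way from $\PP^y_{D_n}$. Under $\nu$, the law of $\om$ is invariant under translations along the wall and has the finite energy property of Lemma \ref{lem:basic}(ii).

\begin{proposition}\label{prop:limit}
Let $e^{-\la}<y<e^\la$, and suppose that $\limsup_n\phi^y_{D_n}(0\lra\partial D_n)>0$. Then $\psi^y(\W)=1$, and there is a boundary limit $\nu$ with $\nu(\W)>0$ and $\nu(\,\cdot\mid\W)=\PP^y$.
\end{proposition}
\begin{proof}
We proceed in three steps.

\emph{Step 1: there is a boundary limit with $\nu(x_0\lra\infty)>0$.} Let $V$ be the set of sites of $\partial D_n$ in the cluster of the origin. Suppose that $V=V_0\ne\emptyset$, and close the at most $3|V_0|$ edges at $V_0$. The origin then lies in an interior cluster that reaches distance $n-1$. By Lemma \ref{lem:basic}(ii),(iii) and Theorem \ref{thm:exp},
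\[
\phi^y_{D_n}(V=V_0)\le C^{|V_0|}e^{-\gamma n}.
\]
Since $L\le Cn$, summing over $V_0$ shows that $\phi^y_{D_n}(1\le|V|\le\delta n)\to0$ for a small enough $\delta>0$. By the hypothesis, the expectation of $|V|$ is thus at least a constant times $n$ along a subsequence. At least a quarter of it comes from one side of the rectangle. Every site of $V$ is connected to distance $n$, so this side gives the required $\nu$.

\emph{Step 2: $\nu(\W)>0$.} Let $p$ be the $\nu$-probability that $x_0$ is the leftmost wall site of an infinite cluster. Restrict $\om$ to $B_N$ with $N$ much larger than $R$. Leftmost sites in the middle half of the base of $B_N$ lie in distinct clusters of diameter at least $R$. By translation invariance and Lemma \ref{lem:BK}, $p\le C\delta_R$ for every $R$, so $p=0$. The same holds for rightmost sites. Hence, almost surely, every infinite cluster that touches the wall does so arbitrarily far away in both directions. By finite energy, this remains true after closing all edges of $B_r$.

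Now suppose that $x_0\lra\infty$. Its cluster contains infinitely many wall sites, and closing $B_r$ breaks it into finitely many pieces. One piece has infinitely many wall sites, so it touches the wall on both sides of $B_r$ and contains an arch over $B_r$. Therefore $\nu(\W)\ge\nu(x_0\lra\infty)>0$.

\emph{Step 3: the conditional law.} Let $I$ be the event that there is an infinite cluster. It does not depend on any finite set of edges. By the Markov property and \eqref{eq:arch}, for an increasing event $E$ that depends on $B_r$,
\[
\psi^y(E)\,\nu(I\cap A_{r,R})\le\nu(E\cap I\cap A_{r,R})\le\psi^y_{B_r}(E)\,\nu(I\cap A_{r,R}).
\]
Letting $R\to\infty$ and then $r\to\infty$ gives $\nu(E\mid\W)=\psi^y(E)$. So $\om$ has law $\psi^y$ under $\nu(\,\cdot\mid\W)$, and in particular $\psi^y(\W)=1$. Finally, the site $o$ moves to infinity in the limit, so the rule of Proposition \ref{prop:rep} for the jumps of finite strands holds under $\nu$. On $\W$ all strands are finite.
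\end{proof}

\section{The boundary magnetization}\label{sec:mag}
\subsection{Positive field}
A positive field aligns every component that has many outer sides. This yields the first of our two estimates.

\begin{proposition}\label{prop:pos}
Let $y_k<y<e^\la$, and suppose that $\limsup_n\phi^y_{D_n}(0\lra\partial D_n)>0$. Then $m(y)\ge0$.
\end{proposition}
\begin{proof}
Here $b>0$. Fix $M\geq1$ and an even integer $N$. For a set $J$ of $N$ consecutive outer sides of $D_n$, put
\[
S_J=\sum_{\sigma\in J}s_\sigma=\sum_K|K\cap J|\,s_K.
\]
We bound the expectation of the negative part $S_J^-$ by conditioning on $\eta$ and splitting the sum into three parts.
\begin{itemize}
\item If $m_K>M$, then $s_K=-1$ has probability at most $e^{-2(bM-\la)}$, by \eqref{eq:signs} and Lemma \ref{lem:comp}(i). These components contribute at most $Ne^{-2(bM-\la)}$.
\item The components with $m_K\le M$ that are not exceptional have independent spins with nonnegative means. Their sum has nonnegative mean and variance at most $MN$, so they contribute at most $\sqrt{MN}$.
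\item The exceptional components with $m_K\le M$ contain $o(n)$ outer sides in expectation, by Lemma \ref{lem:comp}(iii). After averaging over the position of $J$ along one side of $D_n$, they contribute $o(1)$ as $n\to\infty$.
\end{itemize}
Let $\nu$ be the boundary limit from Proposition \ref{prop:limit}, and let $J$ start at $x_0$. By translation invariance of $\PP^y$,
\[
\nu(\W)\,m(y)=\frac1N\,\nu[\one_\W S_J]\ge-\frac1N\,\nu[S_J^-]\ge-e^{-2(bM-\la)}-\sqrt{M/N}.
\]
Let $N\to\infty$ and then $M\to\infty$.
\end{proof}

\subsection{Zero field}
The second estimate says that the wired half-plane measure is spontaneously magnetized at the wall.

\begin{proposition}\label{prop:neg}
If $\psi^{y_k}(\W)=1$, then $m(y_k)<0$.
\end{proposition}
\begin{proof}
Here $b=0$, and we write $\PP=\PP^{y_k}$. We first show that $m(y_k)\ge0$ would make the law of $s$ under $\PP$ invariant under $s\mapsto-s$. Then we show that it is not invariant.

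Let $D$ be a rectangle standing on the wall that is much larger than $B_R$, with $o$ away from $B_R$. Let $\PP_R$ be $\PP^{y_k}_D$ conditioned on all edges outside $B_R$ being open, and call the tiles of these edges \emph{frozen}. Since $\psi^{y_k}_{B_R}\to\psi^{y_k}$ and all strands are finite in the limit, $\PP_R\to\PP$.

Introduce $\eta$ on the tiles of $B_R$ by means of \eqref{eq:six}. A frozen tile keeps its two quarter circles, each of which joins two sides and has weight $e^{-\la s/4}$. All primal sites of frozen tiles have height $h(o)$. So $h(f_i)-h(o)$ equals $0$, or $-s_\sigma$ for a side $\sigma$ of a frozen tile. Call a component \emph{anchored} if it contains a side of a frozen tile. Then \eqref{eq:eta} and \eqref{eq:signs} hold under $\PP_R$, with new fields that satisfy
\[
a_K\le-\la/4\ \text{ if $K$ is anchored},\qquad a_K=0\ \text{ otherwise}.
\]
Hence $\EE_R[s_{\sigma_2}]\le0$ and
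\[
\EE_R[s_{\sigma_1}]\le-\tanh(\la/4)\,p_R,\qquad p_R=\PP_R(\text{the component of $\sigma_1$ is anchored}).
\]
If $m(y_k)\ge0$, it follows that $p_R\to0$.

All fields have the same sign, so the factor \eqref{eq:merge} is at least $\frac12$, and Lemma \ref{lem:comp}(ii) holds under $\PP_R$. Fix $r$. If some side in $B_r$ lies in an anchored component, then gluing all tiles of $B_r$ anchors the component of $\sigma_1$. So this event has probability at most $\eps_0^{-|B_r|}p_R$, which tends to $0$. On its complement, all components that meet $B_r$ have independent symmetric spins. Therefore the law of $s$ under $\PP$ is invariant under $s\mapsto-s$.

Now let $H$ be the height of the infinite cluster, let $u$ be a dual site, and put $\xi=h(u)-H$. Every infinite primal path meets all large arches. So $H$ is the height of every infinite primal path on which $h$ is constant. This shows that $\xi$ is almost surely a function of $s$ alone, and that it changes sign under $s\mapsto-s$. Invariance would then give $\PP(\xi>0)=\frac12$, because $\xi$ is an odd integer.

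On the other hand, $\xi$ is the sum of the jumps of the strands that separate $u$ from the infinite cluster. Their number is odd, and $u$ lies inside each of them. Given $\om$, these jumps are independent. At $b=0$ their means are among
\[
\tanh\la,\qquad\tanh(k\la/4),\qquad\tanh((4-k)\la/4),
\]
which are all positive. Hence $\PP(\xi>0)>\frac12$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:main}(i) and (ii)}
Let $y>y_k$. We claim that
\begin{equation}\label{eq:theta}
\phi^y_{D_n}(0\lra\partial D_n)\to0.
\end{equation}
Suppose not. By Lemma \ref{lem:basic}(i), the hypothesis of Proposition \ref{prop:limit} then holds for every $y'$ with $y_k<y'<\min(y,e^\la)$. For all these $y'$ we get $\psi^{y'}(\W)=1$, and $m(y')\ge0$ by Proposition \ref{prop:pos}. Lemma \ref{lem:cont} now gives $\psi^{y_k}(\W)=1$ and $m(y_k)\ge0$. This contradicts Proposition \ref{prop:neg}, so \eqref{eq:theta} holds.

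By finite energy, for each fixed $r$ the probability that a boundary cluster meets $\Lambda_r$ also tends to $0$. If none does, Lemma \ref{lem:basic}(iii) shows that the conditional law in $\Lambda_r$ lies between $\phi^0_{\Lambda_r}$ and $\phi^0$. Letting $r\to\infty$ proves (i).

If $y<y_k$, then $1/y>1/y_k=y_{4-k}$. By (i) the dual configuration converges to the free measure, which proves (ii). \qed

\subsection{Proof of Theorem \ref{thm:main}(iii)}
By duality it suffices to exclude $\phi^1$. Suppose that $\phi^{y_k}_{D_n}\to\phi^1$ along a subsequence, and write $\PP_n=\PP^{y_k}_{D_n}$. Under $\phi^1$ all strands are finite loops. So $\PP_n$ converges to the law $\PP^{\mathrm w}$ in which $\om$ has law $\phi^1$ and the jumps are independent with mean $\tanh\la$.

We first show that, under $\PP^{\mathrm w}$, the laws of $s$ and $-s$ are mutually singular. Let $H$ be the height of the infinite cluster, and put $\xi_u=h(u)-H$ for dual sites $u$. As in the proof of Proposition \ref{prop:neg}, now with circuits in place of arches, $\xi_u$ is an odd function of $s$. Given $\om$, it is positive with probability at least $\frac12(1+\tanh\la)$. Moreover, $\xi_u$ and $\xi_{u'}$ are conditionally independent unless some loop surrounds both sites. The probability of this tends to $0$ as $|u-u'|\to\infty$. By Chebyshev's inequality, with probability tending to $1$, more than half of the dual sites in a large box have $\xi_u>0$. This proves singularity. So for every $\eps>0$ there are an $r$ and an event $G$, depending on the spins in $\Lambda_r$, with
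\begin{equation}\label{eq:G}
\PP^{\mathrm w}(s\in G)>1-\eps,\qquad\PP^{\mathrm w}(-s\in G)<\eps.
\end{equation}

Let $\mathcal K$ be the set of exceptional components that meet $\Lambda_r$. We claim that $\PP_n(|\mathcal K|>8)\to0$. For $K\in\mathcal K$, the node $P(K)$ contains a primal path from $\Lambda_r$ to $\partial D_n$. With probability tending to $1$, an $\om$-open circuit surrounds $\Lambda_r$. It meets all these paths, so all the nodes $P(K)$ with $K\in\mathcal K$ have the same height.

If $|\mathcal K|>8$, three components of $\mathcal K$ lie on the tree path from $o$ to the same corner. Two of them then have different primal nodes. The height difference of these nodes is a nonempty sum of terms $\pm s_K$. Since $b=0$, we have $|a_K|\le\la$ for all $K$. So, given $\eta$, this sum is nonzero with probability at least $1/(1+e^{2\la})$. This proves the claim.

Finally, condition on an $\eta$ with $|\mathcal K|\le8$, and reverse the spins of all components that meet $\Lambda_r$. Those that are not exceptional have $a_K=0$. By \eqref{eq:signs}, the probability of a configuration therefore decreases by a factor of at most $e^{16\la}$. Hence
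\[
\PP_n(-s\in G)\ge e^{-16\la}\big(\PP_n(s\in G)-\PP_n(|\mathcal K|>8)\big).
\]
For small $\eps$ this contradicts \eqref{eq:G}. \qed

\subsection{Proof of Corollary \ref{cor:potts}}
By the Edwards--Sokal coupling \cite{Gr}, the Potts configuration is obtained from $\phi^y_{D_n}$ by colouring the clusters independently. Interior clusters get a uniform colour from $\{1,\dots,Q\}$, and boundary clusters from $\{1,\dots,Q_b\}$.

If $y>y_k$, the clusters that meet a fixed box are finite in the limit, and we obtain the disordered state. Let $y<y_k$. By Lemma \ref{lem:basic}(iii) and Theorem \ref{thm:exp}, an interior cluster joins $\Lambda_r$ to distance $R$ with probability at most $Cr^2e^{-\gamma(R-r)}$. By convergence to $\phi^1$, with high probability exactly one cluster does so, when $r$, $R$ and $n$ are taken large in this order. This cluster is thus a boundary cluster, and it gets a uniform colour from $\{1,\dots,Q_b\}$. \qed

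\appendix
\section{Counting large boundary clusters}
\begin{lemma}\label{lem:BK}
Let $D$ be a rectangle with side lengths at least $R$, and let $L=|\partial D|$. Consider one of the following.
\begin{enumerate}[label=(\alph*)]
\item A random $\om$ in which, given all other edges, each edge is open with probability at least $\eps$.
\item A random $\eta$ in which, given all other tiles, each tile is glued with probability at least $\eps$.
\end{enumerate}
Let $N_R$ be the number of clusters, respectively components, that meet the boundary and have diameter at least $R$. Then the expectation of $N_R$ is at most $\delta_RL$, where $\delta_R$ depends only on $R$ and $\eps$, and $\delta_R\to0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
We say cluster in both cases, and call a tile \emph{full} if it is open, respectively glued. Fix $r\ge3$ and let $R\ge100r$. Partition $D$ into connected rectangular blocks of tiles, with side lengths between $r$ and $2r$. Keep only the blocks within distance $R$ of the boundary. There are at most $CLR/r^2$ of them.

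Call a block \emph{triple} if, after the connections inside it are erased, three different clusters join it to distance $R/4$. This depends only on the tiles outside the block. So a triple block consists entirely of full tiles with conditional probability at least $\eps^{Cr^2}$.

Take $O(L/R)$ squares of side $R/8$ such that each block lies in the interior of one of them. In one such square, consider a family of mutually non-touching blocks that are triple and full, and contract each of them to a point. Each of these points is a trifurcation: removing it splits its cluster in the square into at least three parts that reach the boundary of the square. By the counting argument of \cite{BK}, there are $O(R)$ trifurcations in the square. The blocks can be divided into nine families of mutually non-touching blocks. So the number $X$ of triple blocks has expectation at most $C_rL$, where $C_r$ depends only on $r$ and $\eps$.

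Each of the $N_R$ clusters meets at least $R/(Cr)$ blocks. A block that is met by three of them is triple, and no block meets more than $Cr^2$ clusters. Therefore
\[
\frac{R}{Cr}\,N_R\le\frac{2CLR}{r^2}+Cr^2X.
\]
Taking expectations bounds the mean of $N_R$ by $(C'/r+C_r'/R)L$. Let $R\to\infty$ and then $r\to\infty$.
\end{proof}

\end{document}
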